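\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\A}{\mathscr{A}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\av}{\operatorname*{avg}}
\newcommand{\nl}[1]{\left\|#1\right\|_{\lim}}

\title{On the liberation of observables by local random dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that free independence is produced by local dynamics on a quantum spin lattice whose sites have a fixed dimension. Firstly, we prove a fourth moment theorem: for random circuits invariant under one-site phases, and for translation invariant finite range Hamiltonians with an arbitrarily weak dephasing noise, the decay of the averaged four-point out-of-time-order correlator forces asymptotic freeness to all orders, in probability. Secondly, we determine the limiting joint distribution of local observables for Haar distributed gates in every space dimension. It is a graph product, in which two observables are free inside the butterfly cone and classically independent outside. On the chain, the transition is located on its exact scale $\sqrt t$. Finally, we prove that the echo of a weak local perturbation converges to the free unitary Brownian motion, so that the free Jacobi process arises from a single chain of qubits.
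\end{abstract}

\maketitle

\section{Reminder and motivation}

Let $P,Q$ be projections in a tracial W$^\star$-probability space and let $Y$ be a free unitary Brownian motion (\cite{Biane}) which is free from them. As $t$ grows, $P$ and $Y_tQY_t^\star$ become free. This is Voiculescu's liberation (\cite{Voi}), and the angles between the two projections are recorded by the free Jacobi process $PY_tQY_t^\star P$ (\cite{Demni}). When $P=Q$ has trace $1/2$, Demni, Hamdi and Hmidi (\cite{DHH}) identified its spectral distribution in the compressed space with that of
\begin{equation}\label{DHHlaw}
\frac14\,[\,2+Y_{2t}+Y_{2t}^\star\,].
\end{equation}
More general pairs were treated afterwards, notably in \cite{CK} and \cite{Hamdi}. The matrix model behind these results is the Brownian motion on a large unitary group, which couples all the degrees of freedom to each other.

Physical evolutions couple only neighboring degrees of freedom, and it is a basic question whether they liberate as well. To state it, attach a copy of $M_q(\mathbb C)$ to each site of $\Z^d$, with $q\geq2$ fixed, and let $\tau$ be the product trace. If $b$ acts on finitely many sites, write $b(x,t)$ for its translate by $x$, evolved for a time $t$. Take $P=(1+a)/2$ and $Q=(1+b)/2$, where $a,b$ are traceless symmetries. The enumeration of words in \cite{DHH}, Section 4, reduces the moments of $PQ(x,t)P$ to
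\begin{equation}\label{OTOC}
\tau\big[(a\,b(x,t))^k\big],\qquad k\geq1 .
\end{equation}
For $k\geq2$ these are the out-of-time-order correlators of many-body physics, and freeness of $P$ and $Q(x,t)$ means that \eqref{OTOC} vanishes for every $k$. Chaotic local dynamics are expected to achieve this at large times (\cite{PFK}, \cite{FKP}).

The standard model of such dynamics is the circuit of independent Haar distributed nearest neighbor gates. There the mean of \eqref{OTOC} is known for $k=2$ (\cite{NVH}, \cite{KRPS}): on the chain, it drops from $1$ to $0$ across the front $|x|=v_Bt+O(\sqrt t)$, where
\begin{equation*}
v_B=\frac{q^2-1}{q^2+1}
\end{equation*}
is the butterfly velocity. Larger values of $k$ were analyzed for this circuit by Vardhan and Wang (\cite{VW}), assuming the validity of the so-called membrane picture. Derivations of freeness are available in other settings: Wigner Hamiltonians (\cite{CES}), a small system coupled to a Haar distributed bath of diverging dimension (\cite{FC}), circuits whose gates have diverging size (\cite{Dow}), and generic dual-unitary circuits, through the special structure of their transfer matrices (\cite{CKF}). To our knowledge, no proof was available for the Haar circuit with fixed $q$, even at $x=0$.

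We prove that the case $k=2$ governs all the others. Our first result, Theorem \ref{Main}, applies to circuits whose gate distribution is invariant under one-site phases, and to every translation invariant finite range Hamiltonian perturbed by a dephasing noise of any strength. Take finitely many space-time points such that, for each pair of them, either commutators or averaged four-point correlators tend to zero. Then the observables placed at these points converge in distribution, in probability, to a graph product: pairs of the first kind commute and pairs of the second kind are free.

For Haar distributed gates the assumptions can be checked, which gives our second result, Theorem \ref{Haar}. In every dimension, observables become free inside one deterministic cone and classically independent outside. In particular, all the correlators \eqref{OTOC} of even order $k$ have the same butterfly velocity. On the chain, freeness holds as soon as
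\begin{equation*}
\frac{v_Bt-|x|}{\sqrt t}\longrightarrow+\infty ,
\end{equation*}
and this condition cannot be weakened. Our third result, Theorem \ref{Echo}, recovers the whole liberation process. If the system is run forward with a weak local perturbation and then backward without it, the resulting unitary converges to $Y$. Thus \eqref{DHHlaw} is a limit law for a chain of qubits.

The proof of Theorem \ref{Main} uses no Weingarten calculus. We insert weak independent phases on many sites at one instant. This hardly changes the law of the dynamics, while it conjugates some letters of a word by $e^{i\lambda H}$, with $H$ a standard Gaussian variable. We then expand in Wick products of the phases. Terms containing a contraction involve a shorter word and are handled by induction. In the remaining term the phases are decoupled, so that its norm is controlled by a four-point correlator. Random diagonal signs were already used to produce freeness, for large delocalized matrices, in \cite{AF}. The four-point computation of Section 4 is a dual form of the one in \cite{NVH} and \cite{KRPS}, which we combine with the shape theorem of Bramson and Griffeath (\cite{BG}).

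We do not obtain rates of convergence, nor the limiting distribution on the front itself. For noisy Hamiltonians, the decay of the four-point correlator remains an assumption.

\section{Local random dynamics and weak random phases}

Let $(\A,\tau)$ be the tracial von Neumann algebra $\bigotimes_{x\in\Z^d}M_q(\mathbb C)$. For a finite set $I\subset\Z^d$, let $\A_I$ be the subalgebra of operators acting on $I$. Such operators are called \emph{local}. Denote by $\vartheta_x$ the translation by $x$, and by $Z_x$ the traceless unitary $\mathrm{diag}(e^{2i\pi j/q})_{0\leq j<q}$ at the site $x$.

We consider random automorphisms $\alpha_{s,t}$ of $\A$, with $\alpha_{r,s}\alpha_{s,t}=\alpha_{r,t}$ for all $r,s,t$, of one of the following kinds.
\begin{itemize}
\item[(B)] \emph{Brickwork circuits}, $d=1$. A gate acts on $\{x,x+1\}$ at the integer time $t$ whenever $x+t$ is even.
\item[(P)] \emph{Poisson circuits}. Gates act on the edges of $\Z^d$ at the times of independent Poisson processes of rate one.
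\item[(H)] \emph{Noisy Hamiltonians}. Fix a local $h_0=h_0^\star$, a number $\gamma>0$ and independent two-sided standard complex Brownian motions $\beta_x$. Then $\alpha_{s,t}$ is the infinite volume limit of $\Ad V_{s,t}$, where $V_{s,s}=1$ and, in the Stratonovich sense,
\begin{equation*}
d_tV_{s,t}=iV_{s,t}\circ\sum_x\big[\vartheta_x(h_0)\,dt+\gamma\,(Z_x\,d\beta_x+Z_x^\star\,d\overline{\beta}_x)\big].
\end{equation*}
\end{itemize}
In (B) and (P), the gates are independent given their positions. Their common law on $U(q^2)$ is assumed to be \emph{invariant under right multiplication by $D\otimes D'$, for all diagonal unitaries $D,D'$}. For a local $a$ we set $\alpha_{s,t}(a)=\Ad(G_1\cdots G_k)(a)$, where $G_1,\dots,G_k$ is the chronological list of the almost surely finitely many gates in $(s,t]$ causally connected to $a$. In (H), factoring out the commuting one-site noises leaves a bounded time-dependent interaction of finite range. Hence the limit exists for all continuous paths $\beta_x$, by the Lieb--Robinson bounds (\cite{NSY}).

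The \emph{noise} $\omega$ consists of the gates and their positions, or of the increments of the $\beta_x$. Its restrictions to disjoint time intervals are independent. Its law is invariant under the translation group $\Gamma$, where $\Gamma=\{(x,t)\in\Z^2: x+t\text{ even}\}$ in case (B) and $\Gamma=\Z^d\times\mathbb R$ otherwise.

Let $\M$ be the algebra of bounded random elements of $\A$, with trace $\varphi=\E\circ\tau$ and norms $\|a\|_r=\varphi(|a|^r)^{1/r}$. When auxiliary random variables are present, $\E$ integrates them too. For $z=(x,t)\in\Gamma$, let $\omega_z$ be the noise seen from $z$, and define $a(z)\in\M$ for $a\in\M$ by
\begin{equation*}
a(z):\ \omega\longmapsto\alpha_{0,t}\,\vartheta_x\big(a[\omega_z]\big).
\end{equation*}
This is a $\varphi$-preserving action of $\Gamma$ by automorphisms of $\M$. It preserves the $\star$-algebra $\M_0$ of elements depending only on the noise in some bounded time interval. We call $a$ \emph{centered} if $\tau(a)=0$ almost surely. By polar decomposition, every contraction of $\M_0$ is the mean of two unitaries of $\M_0$.

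A sequence $z_n=(x_n,t_n)$ in $\Gamma$ is called \emph{spacelike} if $\|[a(z_n),b]\|_2\to0$ for all local $a,b$. It is called \emph{timelike} if $|t_n|\to\infty$ and
\begin{equation}\label{Four}
\varphi\big(a(z_n+z)\,b\,a(z_n+z)^\star\,b^\star\big)\longrightarrow0
\end{equation}
for all $z\in\Gamma$ and all traceless local $a,b$. Both properties pass to subsequences and to $(-z_n)$.

Given a set $S$ of $K$ sites, let $(g_x)_{x\in S}$ be independent standard complex Gaussian variables, independent of the noise. Put
\begin{equation}\label{Def}
\begin{aligned}
H&=\frac1{\sqrt{2K}}\sum_{x\in S}(g_xZ_x+\overline g_xZ_x^\star),\\
\Sc(X)&=\frac1{2K}\sum_{x\in S}(Z_xXZ_x^\star+Z_x^\star XZ_x).
\end{aligned}
\end{equation}
On each joint eigenspace of the $Z_x$, the operator $H$ is a standard real Gaussian variable. Its spectral distribution with respect to $\varphi$ is therefore standard Gaussian, for every $K$.

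\begin{lem}\label{Mix}
\textup{(i)} If $(z_n)$ is spacelike, then $\|[a(z_n),b]\|_2\to0$ for all $a,b\in\M$.

\textup{(ii)} If $(z_n)$ is timelike, $z\in\Gamma$ and $c\in\M_0$ is centered, then
\begin{equation*}
\limsup_n\|\Sc(c(z_n+z))\|_2\leq\|c\|_2/\sqrt K .
\end{equation*}
\end{lem}

{\it Proof}: For (i), use Kaplansky's theorem to approximate $a,b$ boundedly in $L^2$ by finite sums of local operators with bounded random coefficients.

For (ii), expand the squared norm of each half of $\Sc$. Since $Z_x^\star Z_y$ is traceless for $x\neq y$, it suffices to prove \eqref{Four} with $c$ in place of $a$. We may assume $t_n\to+\infty$, the case $t_n\to-\infty$ being symmetric. Replacing $c$ by $c(z')$ and $z$ by $z-z'$, we may also assume that $c$ depends only on the noise at positive times. The expression \eqref{Four} is $L^2$-continuous in $c$, uniformly in $n$. So we may take $c=\sum f_ja_j$, a finite sum in which the $a_j$ are local and traceless and the $f_j$ are bounded functions of the noise at positive times. For $y=z_n+z$ and $n$ large, the $f_j(y)$ are independent of the $a_j(y)$. The expression then equals
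\begin{equation*}
\sum_{j,l}\E(f_j\overline f_l)\,\varphi\big(a_j(y)\,b\,a_l(y)^\star b^\star\big),
\end{equation*}
which tends to zero by polarization of \eqref{Four}. $\hfill\blacksquare$

\medskip
The next lemma says that $e^{i\lambda H}$ can be inserted in the dynamics almost without changing its law.

\begin{lem}\label{Insert}
Let $\lambda,\delta>0$. For every large enough $K$ there is $\rho>0$ with the following property. For any set $S$ of $K$ sites and any time $\sigma$, one can build from $(\omega,g)$ a noise $\omega'$, with dynamics $\alpha'$, and a random unitary $\tilde u\in\A$ such that:
\begin{itemize}
\item the laws of $\omega$ and $\omega'$ are within $\delta$ in total variation;
\item $\|\tilde u-e^{i\lambda H}\|_2\leq\delta$;
\item with probability at least $1-\delta$, the noises $\omega,\omega'$ agree outside the time window $[\sigma-\rho,\sigma+\rho]$, and
\begin{equation*}
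\alpha'_{s,t}=\alpha_{s,\sigma}\circ\Ad\tilde u\circ\alpha_{\sigma,t},\qquad s<\sigma-\rho,\quad t>\sigma+\rho .
\end{equation*}
\end{itemize}
\end{lem}

{\it Proof}: For circuits, take $\tilde u=e^{i\lambda H}$, which is a product of one-site diagonal unitaries $u_x$. For each $x\in S$, multiply on the right by $u_x$ the last gate touching $x$ at a time $\leq\sigma$. This does not change the law of the noise. If $\rho$ is large, all the modified gates lie in the window with probability at least $1-\delta$.

In case (H), add to $\beta_x$, $x\in S$, the constant drift $\lambda g_x/(\gamma\rho\sqrt{2K})$ during $[\sigma,\sigma+\rho]$. This adds $\lambda H/\rho$ to the Hamiltonian. Hence the third property holds with $\tilde u=\tilde u_{\sigma+\rho}$, where
\begin{equation*}
\partial_t\tilde u_t=i(\lambda/\rho)\,\tilde u_t\,\alpha_{\sigma,t}(H),\qquad\tilde u_\sigma=1 .
\end{equation*}
Duhamel's formula and the orthonormality of the $g_x,\overline g_x$ give
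\begin{equation*}
\|\tilde u-e^{i\lambda H}\|_2\leq\lambda\sup_{0\leq t\leq\rho}\|\alpha_{\sigma,\sigma+t}(H)-H\|_2=\lambda\sup_{0\leq t\leq\rho}\|\alpha_{0,t}(Z_0)-Z_0\|_2 .
\end{equation*}
This is at most $\delta$ for a small $\rho$ which does not depend on $K$. In law, the only effect of the drift is to multiply the variances of the $K$ independent increments $\beta_x(\sigma+\rho)-\beta_x(\sigma)$ by $1+\lambda^2/(2\gamma^2\rho K)$. The relative entropy is thus $O(1/K)$, and Pinsker's inequality gives the first property. $\hfill\blacksquare$

\section{From the fourth moment to all the moments}

Fix sequences $z_v^n=(x_v^n,t_v^n)$ in $\Gamma$, indexed by \emph{types} $v\in\{1,\dots,m\}$. Assume that for $v\neq v'$ the sequence $(z_v^n-z_{v'}^n)_n$ is either spacelike or timelike. We say accordingly that $v$ is spacelike or timelike to $v'$. A list of types $(v_1,\dots,v_k)$ is \emph{reduced} if any two equal entries are separated by an entry which is timelike to them.

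Recall the graph product of $m$ copies of $(\A,\tau)$ (\cite{Mlo}, \cite{CF}). In it, copies of spacelike types commute, and a product of traceless elements along a nonempty reduced list has trace zero. These two rules determine all the moments, by the usual centering procedure. When all the pairs are timelike, one gets the free product.

\begin{teo}\label{Main}
Consider a dynamics of kind \textup{(B)}, \textup{(P)} or \textup{(H)}. For every nonempty reduced list $(v_1,\dots,v_k)$ and all traceless local $a_1,\dots,a_k$,
\begin{equation*}
\lim_n\ \E\,\big|\tau\big(a_1(z^n_{v_1})\cdots a_k(z^n_{v_k})\big)\big|^2=0 .
\end{equation*}
Consequently, the trace $\tau$ of any polynomial in local operators placed at $z_1^n,\dots,z_m^n$ converges in probability to its value in the graph product.
\end{teo}

It suffices to argue along a subsequence of any given subsequence. After relabeling, we may therefore assume that $t_1^n\leq\dots\leq t_m^n$, and that each difference $t_v^n-t_{v'}^n$ is bounded or tends to $\pm\infty$.

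A \emph{letter of type $v$} is a sequence $(a(z_v^n))_n$, where $a\in\M_0$ is a fixed contraction. It is centered, or unitary, if $a$ is. A word is a product of letters, and it is reduced if its list of types is. For bounded sequences set
\begin{equation*}
\nl X=\limsup_n\|X_n\|_2 ,
\end{equation*}
and write $X\equiv X'$ if $\nl{X-X'}=0$. By Lemma \ref{Mix}, letters of spacelike types commute modulo $\equiv$. Finally, the \emph{length relative to a type $p$} of a word with types $(v_1,\dots,v_k)$ is
\begin{equation*}
|p-v_1|+|v_1-v_2|+\dots+|v_{k-1}-v_k|+|v_k-p| .
\end{equation*}
Theorem \ref{Main} will follow from a stronger statement, which is better suited to induction.

\begin{pro}\label{Key}
For every integer $\ell$ there is a function $\eta_\ell$, with $\eta_\ell(N)\to0$ as $N\to\infty$, such that the following holds. Let $p$ be a type. Let $w$ be a reduced word of centered letters, of length at most $\ell$ relative to $p$, containing a letter timelike to $p$. Let $L_1,\dots,L_N$ be letters of type $p$, and let $R_1,\dots,R_N$ be unitary letters of type $p$ such that $R_iR_j^\star$ is centered for $i\neq j$. Then
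\begin{equation*}
\nl{\frac1N\sum_{i=1}^NL_i\,w\,R_i}\leq\eta_\ell(N).
\end{equation*}
\end{pro}

{\it Proof}: The statement is empty for $\ell\leq1$. Assume it for $\ell-1$, and write $T(X)=N^{-1}\sum L_iXR_i$, which is a contraction for $\|\cdot\|_2$.

We may suppose that \emph{the last letter of $w$ has a type $v$ timelike to $p$}. Indeed, consider the letters following the last one which is timelike to $p$. Those spacelike to $p$ can be moved to the right of the $R_i$ and then dropped. The product of the others is a letter of type $p$, hence a mean of two unitary letters, and these can be absorbed in the $R_i$. What remains of $w$ is reduced, and its length has not increased. It has at most $\ell$ letters.

Fix $\varepsilon\in(0,1)$ and choose $\lambda$ with $e^{-\lambda^2/2}=\varepsilon$. Below, $C$ denotes constants depending only on $\ell$, and $C_\varepsilon$ constants depending only on $\ell$ and $\varepsilon$.

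\medskip
\emph{Step 1: inserting the phases.} Take $K$ large, a set $S$ of $K$ sites, and $\rho$ as in Lemma \ref{Insert} with $\delta=\varepsilon^2$. Let $y=z_p^{n_0}-z_v^{n_0}$, where $n_0$ is a large fixed integer. From now on, $Z_x$ stands for the letter $(Z_x(z_v^n+y))_n$, which has type $v$, and $H,\Sc$ are given by \eqref{Def} with these letters. By Lemma \ref{Mix}(ii) and the invariance of $\varphi$, we can choose $n_0$ so large that
\begin{equation}\label{Small1}
\nl{\Sc(b)}\leq2/\sqrt K\quad\text{for every letter $b$ of type $v$ in $w$.}
\end{equation}
Whatever the value of $n_0$, the same lemma gives
\begin{equation}\label{Small2}
\nl{\Sc(R_iR_j^\star)}\leq1/\sqrt K,\qquad i\neq j .
\end{equation}

Let $\sigma_n$ be the time coordinate of $z_v^n+y$. Each letter of $w$, and each $L_i,R_i$, is defined by an element of $\M_0$ depending only on the noise in some interval $[-D,D]$. Enlarge $n_0$ so that, for $n$ large, the window $[\sigma_n-\rho,\sigma_n+\rho]$ avoids all the intervals $[t_{v'}^n-D,t_{v'}^n+D]$. This is possible because $t_{v'}^n-t_v^n$ is bounded or diverges, while $|\sigma_n-t_v^n|$ is a constant which tends to infinity with $n_0$. The window lies between $t_v^n$ and $t_p^n$. Call a type \emph{near} if its time lies on the same side of the window as $t^n_p$, and \emph{far} otherwise. Thus $v$ is far, and a type $v'$ timelike to $v$ is near exactly when $v'-v$ and $p-v$ have the same sign.

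Apply Lemma \ref{Insert} at time $\sigma_n$, on the corresponding translate of $S$. Up to one common automorphism of $\A$, which does not affect norms, passing from $\omega$ to $\omega'$ conjugates the letters later than the window by $\alpha_{0,\sigma_n}(\tilde u)$ and leaves the others unchanged. Equivalently, it conjugates the earlier letters by the adjoint and leaves the later ones unchanged. Since $g$ and $-g$ have the same law, we obtain in both cases
\begin{equation}\label{Conj}
\nl{T(w)}\leq\nl{T(w^u)}+C\varepsilon .
\end{equation}
Here $w^u$ is obtained from $w$ by conjugating every far letter by $u=e^{i\lambda H}$. On the right-hand side, $T$ and the letters of $w$ refer to the original noise, and are independent of $g$.

\medskip
\emph{Step 2: reducing $w^u$.} For fixed $g$, $u$ is a letter of type $v$. Call \emph{separators} the letters of $w$ which are timelike to $v$, and regard both ends of $w$ as additional separators of type $p$. A \emph{gap} is the possibly empty stretch between two consecutive separators. Since $w$ is reduced, a gap contains at most one letter $b$ of type $v$, and its other letters are spacelike to $v$. The latter commute with $u$ modulo $\equiv$, by Lemma \ref{Mix}(i) and dominated convergence in $g$.

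Let $\chi$ be $1$ if the left separator of the gap is far and $0$ otherwise, and define $\chi'$ likewise for the right one. In $w^u$, the factors of type $v$ in the gap can be gathered into one \emph{block}
\begin{equation*}
u^{1-\chi}\,b\,u^{\chi'-1}\quad\text{if $b$ is present},\qquad u^{\chi'-\chi}\quad\text{otherwise}.
\end{equation*}
In the first case we put the block in the place of $b$. In the second case there is no block if $\chi=\chi'$. If $\chi\neq\chi'$, the types of the two separators lie on opposite sides of the integer $v$. So, on the way from one to the other, two consecutive types lie on opposite sides of $v$, and we put the block between them.

We obtain a word $\tilde w\equiv w^u$ in which each block counts as one letter of type $v$. It is reduced, because distinct blocks lie in distinct gaps and no letter was deleted. By the choice of the places, \emph{it has the same length relative to $p$ as $w$}. Call \emph{slots} the occurrences of $u^{\pm1}$ in $\tilde w$, and number them $1,\dots,r$ from left to right. Then $r\leq2\ell$. Since $w$ ends with a letter of type $v$ and $p$ is near, \emph{$\tilde w$ ends with a slot}.

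\medskip
\emph{Step 3: the Wick expansion.} Let $\mathrm{He}_j$ be the monic Hermite polynomials. The series
\begin{equation*}
e^{i\lambda s}=e^{-\lambda^2/2}\sum_{j\geq0}\frac{(i\lambda)^j}{j!}\,\mathrm{He}_j(s)
\end{equation*}
converges in $L^{4\ell}$ of the standard Gaussian measure, and its constant term is $\varepsilon$. Hence a finite combination $F$ of the $\mathrm{He}_j$ with $j\geq1$, depending only on $\ell,\varepsilon$, satisfies $\|u^{\pm1}-F(\pm H)\|_{4\ell}\leq2\varepsilon$. By H\"older's inequality, substituting $F(\pm H)$ in all the slots changes $\tilde w$ by at most $C\varepsilon$ in $L^2$. It remains to bound $T(X)$, where $X$ is $\tilde w$ with the $i$-th slot replaced by $\mathrm{He}_{j_i}(H)$ and $1\leq j_i\leq\deg F$.

Let $\Lambda=S\times\{+,-\}$. For $\iota=(x,+)$ put $(g_\iota,Z_\iota)=(g_x,Z_x)$, and for $\iota=(x,-)$ put $(g_\iota,Z_\iota)=(\overline g_x,Z_x^\star)$. As the $Z_\iota$ commute, we have in terms of Wick products
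\begin{equation*}
\mathrm{He}_j(H)=(2K)^{-j/2}\sum_{\iota\in\Lambda^j}{:}\,g_{\iota_1}\cdots g_{\iota_j}\,{:}\ Z_{\iota_1}\cdots Z_{\iota_j}.
\end{equation*}
The $i$-th slot thus consists of $j_i\geq1$ \emph{positions}. The multiplication formula for Wick products (\cite{Janson}, Chapter 3) gives $X=\sum_\pi X_\pi$. The sum runs over the partial pairings $\pi$ of the positions with no pair inside a slot, and if $f$ positions are unpaired, then
\begin{equation*}
X_\pi=(2K)^{-f/2}\sum_{\iota\in\Lambda^f}{:}\,g_{\iota_1}\cdots g_{\iota_f}\,{:}\ \av_{\kappa\in\Lambda^\pi}W(\iota,\kappa).
\end{equation*}
Here $\av$ is the uniform average. The word $W(\iota,\kappa)$ carries $Z_{\iota_1},\dots,Z_{\iota_f}$ at the unpaired positions, and $Z_{\kappa_e},Z_{\kappa_e}^\star$ at the two positions of each pair $e\in\pi$. The $g_\iota$ are orthonormal and symmetrization is a contraction, so
\begin{equation}\label{Wick}
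\|T(X_\pi)\|_2^2\leq f!\ \av_\iota\Big\|T\big(\av_\kappa W(\iota,\kappa)\big)\Big\|_2^2 .
\end{equation}
Both $f!$ and the number of pairings are at most $C_\varepsilon$.

\medskip
\emph{Step 4: nonempty pairings.} Choose a pair $e\in\pi$ joining slots $i<i'$ with $i'-i$ minimal. The factors within a slot commute. Averaging over $\kappa_e$ therefore gives $W_1\,\Sc(W_2)\,W_3$, where $W_1,W_3$ are contractions and $W_2$ is the part of $W$ strictly between the two slots. It suffices to bound $\Sc(W_2)$ in quadratic mean over the other indices.

If the two slots belong to one block, then $W_2=b$ and \eqref{Small1} applies. Otherwise $W_2=b'W'b''$, where $b',b''$ are letters of type $v$, possibly equal to $1$, and $W'$ is the subword strictly between the two blocks. The word $W'$ is reduced and contains a letter timelike to $v$. Its length relative to $v$ is at most $\ell-1$, since it is a part of the length of $\tilde w$ which omits the last term $|v-p|$.

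The letters of $W'$ are centered, except for the blocks $c$ containing a slot. By the minimality of $i'-i$, no pair has both of its positions in such a block. Fixing all the indices in $c$ but one, we can write $\tau(c)=\tau(c'Z_\iota)$, with $c'$ a contraction and $\iota$ uniform in $\Lambda$. Each of the families $(Z_x)$ and $(Z_x^\star)$ is orthonormal, so Bessel's inequality gives
\begin{equation*}
\av|\tau(c)|^2\leq1/K .
\end{equation*}
At a cost $C/\sqrt K$ in quadratic mean, we may thus replace each such $c$ by $c-\tau(c)$, which is twice a centered letter.

Now write $b''$ as the mean of two unitary letters $b''_1,b''_2$. Apply the induction hypothesis, with $v,K$ in place of $p,N$, to each half of $\Sc$, taking
\begin{equation*}
L_x=Z_x^{\pm1}b',\qquad R_x=b''_jZ_x^{\mp1},\qquad x\in S .
\end{equation*}
Its bound does not depend on the letters, and the indices range over a finite set. Therefore
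\begin{equation*}
\nl{T(X_\pi)}\leq C_\varepsilon\big(\eta_{\ell-1}(K)+K^{-1/2}\big),\qquad\pi\neq\emptyset .
\end{equation*}

\medskip
\emph{Step 5: the empty pairing.} Since $\tilde w$ ends with a slot, $W=W''Z_{\iota_f}$, where the contraction $W''$ does not depend on $\iota_f$. Averaging over this index alone,
\begin{align*}
\av_{\iota_f}\|T(W''Z_{\iota_f})\|_2^2&=\frac1{N^2}\sum_{i,j}\varphi\big(L_iW''\,\Sc(R_iR_j^\star)\,W''^\star L_j^\star\big)\\
&\leq\frac1N+\max_{i\neq j}\|\Sc(R_iR_j^\star)\|_2 .
\end{align*}
By \eqref{Small2} and \eqref{Wick}, $\nl{T(X_\emptyset)}\leq C_\varepsilon(N^{-1/2}+K^{-1/4})$.

\medskip
Together with \eqref{Conj}, these estimates show that for every large $K$,
\begin{equation*}
\nl{T(w)}\leq C\varepsilon+C_\varepsilon\big(N^{-1/2}+K^{-1/4}+\eta_{\ell-1}(K)\big).
\end{equation*}
Letting $K\to\infty$, we can take $\eta_\ell(N)=\inf_\varepsilon(C\varepsilon+C_\varepsilon N^{-1/2})$. $\hfill\blacksquare$

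\medskip
{\it Proof of Theorem \ref{Main}}: Let $w$ be the word in the statement, with its letters normalized to be contractions. Suppose that some type $p$ is timelike to a letter of $w$. Take $R_i=Z_{x_i}(z_p^n)$ for $N$ distinct sites $x_i$, and $L_i=R_i^\star$. Then $\tau(w)=\tau(N^{-1}\sum L_iwR_i)$, so that $\nl{\tau(w)}\leq\eta_\ell(N)$ for a fixed $\ell$ and every $N$. Hence $\tau(w)\equiv0$.

Otherwise the $v_i$ are distinct and pairwise spacelike. Write $w=a_1(z_{v_1}^n)w'$ with $a_1\in\A_I$. For every unitary $c\in\A_I$, the letter $c(z^n_{v_1})$ commutes with $w'$ modulo $\equiv$, so $\tau(w)\equiv\tau((ca_1c^\star)(z_{v_1}^n)w')$. The Haar average of $ca_1c^\star$ is zero, and again $\tau(w)\equiv0$.

Both rules defining the graph product now hold in the limit, which proves the last assertion. $\hfill\blacksquare$

\section{The case of Haar distributed gates}

In this section the gates are Haar distributed, and we identify the timelike and spacelike directions.

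\begin{teo}\label{Haar}
Let $q\geq2$ and let $z_n=(x_n,t_n)\in\Gamma$.

\textup{(i)} For the circuits \textup{(B)} and \textup{(P)} on $\Z$, the sequence $(z_n)$ is timelike if
\begin{equation*}
\frac{v_B|t_n|-|x_n|}{\sqrt{1+|t_n|}}
\end{equation*}
tends to $+\infty$, and spacelike if this ratio tends to $-\infty$.

\textup{(ii)} For the circuit \textup{(P)} on $\Z^d$, there is a norm $|\cdot|_B$ on $\mathbb R^d$ such that a sequence tending to infinity is timelike if $\limsup|x_n|_B/|t_n|<1$, and spacelike if $\limsup|t_n|/|x_n|_B<1$.

Hence local operators placed at finitely many points, whose differences satisfy these conditions, converge in distribution, in probability, to the corresponding graph product.
\end{teo}

Let $E_I$ be the normalized partial trace over the finite set $I$, that is, the conditional expectation onto the commutant of $\A_I$. Define a random set $I_t$, with $I_0=I$, as follows. Whenever a gate acts on an edge having exactly one endpoint in the set, the other endpoint is added with probability $q^2/(q^2+1)$, and otherwise the first endpoint is removed.

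\begin{lem}\label{Dual}
For a local $a$ and $z=(x,t)\in\Gamma$ with $t\geq0$,
\begin{equation*}
\|E_I(a(z))\|_2^2=\E\,\tau\big(|E_{I_t}(\vartheta_xa)|^2\big).
\end{equation*}
Moreover, $I_t$ eventually becomes empty with probability $q^{-2|I|}$.
\end{lem}

{\it Proof}: A gate $G$ on an edge inside $I$, or disjoint from $I$, commutes with $E_I$. Suppose that $G$ acts on $\{y,y'\}$, with $y\in I$ and $y'\notin I$. By Schur's lemma, the mean of $\Ad G^\star\circ E_{\{y\}}\circ\Ad G$ acts on the traceless elements of $\A_{\{y,y'\}}$ as a scalar. Taking traces, this scalar is $(q^2-1)/(q^4-1)$. Therefore
\begin{equation*}
\E\big[\Ad G^\star\circ E_I\circ\Ad G\big]=\frac{q^2}{q^2+1}E_{I\cup\{y'\}}+\frac1{q^2+1}E_{I\setminus\{y\}}.
\end{equation*}
The formula follows by conditioning on the positions of the gates and integrating the gates in $\alpha_{0,t}^{-1}E_I\alpha_{0,t}$ in chronological order. The successive values of the cardinality of the set form a random walk with odds $q^2:1$, absorbed at zero. The second assertion is then the gambler's ruin formula. $\hfill\blacksquare$

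\medskip
{\it Proof of Theorem \ref{Haar}}: By symmetry we may assume $t_n\geq0$. The processes $I_t$ can be coupled for all initial sets. At each gate, with probability $1/(q^2+1)$ each, one of the two endpoints copies the state of the other; with the remaining probability, both become occupied if one of them is. In this coupling, $I_t$ is the union of the processes started from the single sites of $I$.

For $d=1$, a process started from one site is an interval as long as it survives. Until extinction, its endpoints follow random walks with drifts $-v_B$ and $v_B$, after the first layer in case (B). Their fluctuations are of order $\sqrt t$.

For the circuit (P) on $\Z^d$, the process $I_t$ is, up to a constant time change, the biased voter model of Williams and Bjerknes with bias $q^2>1$. The theorem of Bramson and Griffeath (\cite{BG}) provides a norm $|\cdot|_B$ with the following property. For every $\delta>0$, almost surely on survival, the process started from the origin satisfies
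\begin{equation*}
\{x\in\Z^d:|x|_B\leq(1-\delta)t\}\subset I_t\subset\{x\in\Z^d:|x|_B\leq(1+\delta)t\}
\end{equation*}
for all large $t$.

Let $a$ be local. Under the second condition of (i) or (ii), $I_{t_n}$ misses the support of $\vartheta_{x_n}a$ with probability tending to one. By Lemma \ref{Dual}, $\|E_I(a(z_n))-a(z_n)\|_2\to0$ for every $I$. So $(z_n)$ is spacelike.

Under the first condition, with probability tending to one, $I_{t_n}$ either is empty or contains that support. For traceless $a$, Lemma \ref{Dual} gives
\begin{equation}\label{Equi}
\|E_I(a(z_n))\|_2^2\longrightarrow q^{-2|I|}\,\|a\|_2^2\qquad\text{for every finite }I .
\end{equation}
Let $b\in\A_I$ be traceless and set
\begin{equation*}
\Psi(X)=\int(cbc^\star)\,X\,(cbc^\star)^\star\,dc ,
\end{equation*}
where $c$ is a product of independent Haar unitaries on the sites of $I$. Under conjugation by $U(q)^I$, the space $\A_I$ splits into $2^{|I|}$ inequivalent irreducible subspaces, and the projections onto them span the same space as the $E_J$, $J\subset I$. Hence $\Psi=\sum_{J\subset I}c_JE_J$ for some scalars $c_J$. Taking normalized traces of these operators on $\A_I$ gives $\sum c_Jq^{-2|J|}=|\tau(b)|^2=0$.

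With probability tending to one, every site of $I$ is touched by a gate in $(0,t_n]$, and the factors of $c$ can then be absorbed in the first such gates. So by \eqref{Equi},
\begin{equation*}
\varphi\big(a(z_n)\,b\,a(z_n)^\star b^\star\big)=\sum_{J\subset I}c_J\|E_J(a(z_n))\|_2^2+o(1)\longrightarrow0 .
\end{equation*}
The conditions on $z_n$ are unchanged by a fixed translation, so $(z_n)$ is timelike. Theorem \ref{Main} gives the last assertion. $\hfill\blacksquare$

\medskip
For two projections, the limit inside the cone is the stationary distribution of the free Jacobi process.

\begin{cor}
Let $P,Q$ be local projections with traces $\theta_1,\theta_2\in(0,1)$. Along a timelike sequence, the spectral distribution of $PQ(z_n)P$ in $(\A,\tau)$ converges weakly, in probability, to
\begin{equation*}
(1-\theta_1\wedge\theta_2)\,\delta_0+(\theta_1+\theta_2-1)_+\,\delta_1+\frac{\sqrt{(s_+-s)(s-s_-)}}{2\pi s(1-s)}\,{\bf 1}_{[s_-,s_+]}(s)\,ds ,
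\end{equation*}
where $s_\pm=\big(\sqrt{\theta_1(1-\theta_2)}\pm\sqrt{\theta_2(1-\theta_1)}\big)^2$. Along a spacelike sequence, it converges to $(1-\theta_1\theta_2)\delta_0+\theta_1\theta_2\delta_1$.
\end{cor}

{\it Proof}: The measures are carried by $[0,1]$. By Theorem \ref{Main}, their moments converge to those associated with two free projections (\cite{VDN}, Section 3.6), or with two independent commuting ones. $\hfill\blacksquare$

\section{Dynamical derivation of the free Jacobi process}

Consider any dynamics of Section 2, and $\zeta\in\Gamma$ with positive time coordinate such that $(k\zeta)_{k\geq1}$ is timelike. For Haar distributed gates, $\zeta=(0,2)$ will do. Let $h=h^\star$ be local, with $\tau(h)=0$ and $\tau(h^2)=1$, and let $\epsilon_k$ be independent symmetric signs, independent of the noise. Kick the system at each point $k\zeta$ with the unitary $\exp(i\epsilon_kh/\sqrt n)$. Running the kicked dynamics forward through $[nt]$ kicks, and the original one backward, amounts to conjugating by the echo operator
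\begin{equation*}
Y_t^{(n)}=\prod_{k=1}^{[nt]}\exp\Big(\frac{i\epsilon_k}{\sqrt n}\,h(k\zeta)\Big),
\end{equation*}
where $k$ increases from left to right. Let $Y$ be the free unitary Brownian motion solving $dY_t=iY_t\,dX_t-\frac12Y_t\,dt$, $Y_0=1$, where $X$ is a free additive Brownian motion which is free from $\A$ (\cite{Biane}).

\begin{teo}\label{Echo}
The trace $\tau$ of any $\star$-polynomial in local operators and in finitely many $Y^{(n)}_t$ converges in probability to the trace of the same polynomial in these operators and in the $Y_t$.
\end{teo}

{\it Proof}: Let $w_n$ be a monomial in local contractions, with $r$ factors of the form $Y_s^{(n)}$ or $Y_s^{(n)\star}$, $s\leq t$. Let $\hat w_n$ be the same monomial with $h(k\zeta)$ replaced by the standard semicircular variable $\sqrt n(X_{k/n}-X_{(k-1)/n})$. By symmetry, $\tau(\hat w_n)$ does not depend on the signs. When they all equal $1$, the products form the exponential Euler scheme for $Y$, which converges in $L^2$. So $\tau(\hat w_n)$ tends to the announced limit. It remains to prove that
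\begin{equation*}
\E\,\tau(w_n)-\tau(\hat w_n)\to0,\qquad\E|\tau(w_n)|^2-|\tau(\hat w_n)|^2\to0 .
\end{equation*}

Expand all the exponentials and average over the signs. Only terms in which each index $k$ occurs an even number $m_k$ of times survive. Put $c=2r\max(\|h\|,2)$. In either model, and for either moment, the terms with given multiplicities contribute in absolute value at most
\begin{equation*}
\prod_k\frac{(c/\sqrt n)^{m_k}}{m_k!}.
\end{equation*}
Hence the terms with some $m_k\geq4$ contribute $O(1/n)$. Those with exactly $j$ indices $k_1<\dots<k_j$, each occurring twice, contribute at most $(tc^2/2)^j/j!$. This is summable, so we may fix $j$. We may also discard the tuples in which two of $0,k_1,\dots,k_j$ are within $\sqrt n$ of each other, since they contribute $O(n^{-1/2})$.

Along any sequence of remaining tuples, the points $0,k_1\zeta,\dots,k_j\zeta$ are pairwise timelike. By Theorem \ref{Main}, each trace in the expansion therefore converges in $L^2$, uniformly over these tuples, to its value for free copies of $h$ which are free from $\A$. Each copy occurs at most twice, so this value depends on $h$ only through $\tau(h)=0$ and $\tau(h^2)=1$. It thus equals the value for semicircular variables, which proves both limits. $\hfill\blacksquare$

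\begin{cor}
For local projections $P,Q$, the process $PY_t^{(n)}QY_t^{(n)\star}P$ converges in distribution, in probability, to the free Jacobi process $PY_tQY_t^\star P$. If $P=Q$ has trace $1/2$, its spectral distribution in $(P\A P,2\tau)$ converges to that of \eqref{DHHlaw}.
\end{cor}

{\it Proof}: Combine Theorem \ref{Echo} with the result of \cite{DHH} recalled in Section 1. $\hfill\blacksquare$

\section{Further developments: sharpness of the assumptions}

\subsection{The front in dimension one}
The scale $\sqrt t$ in Theorem \ref{Haar}(i) is exact, as the four-point function already shows (\cite{NVH}, \cite{KRPS}). Let $t_n\to+\infty$ and $(|x_n|-v_Bt_n)/\sqrt{t_n}\to\xi\in\mathbb R$. Let $a\in\A_{\{0\}}$ be traceless with $\|a\|_2=1$, and start $I_t$ from $\{0\}$. The survival event is asymptotically independent of the rescaled fluctuations of the endpoints. Lemma \ref{Dual} and the central limit theorem therefore give
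\begin{equation*}
\|E_{\{0\}}(a(z_n))\|_2^2=\mathbb P(x_n\notin I_{t_n})\longrightarrow q^{-2}+(1-q^{-2})\,\Phi(\xi/\varsigma).
\end{equation*}
Here $\Phi$ is the standard Gaussian distribution function, $\varsigma^2=1-v_B^2$ in case (B), and $\varsigma=1$ in case (P). Freeness would give the limit $q^{-2}$ and commutation would give $1$, so neither holds on the front. Finding the limiting spectral distribution of $PQ(z_n)P$ as a function of $\xi$ remains open.

\subsection{Other gate distributions}
The invariance under phases cannot be dropped from Theorem \ref{Main}. Take $q=2$ and gates uniformly distributed on the two-qubit Clifford group. The mean of $G^{\otimes2}\otimes\overline G^{\otimes2}$ is then the same as for the Haar measure, so the timelike and spacelike sequences are the same. But if $a,b$ are Pauli matrices, then $a(z)$ is a signed product of Pauli matrices. Hence $(a(z)b)^2=\pm1$ and
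\begin{equation*}
\tau\big[(a(z)b)^4\big]=1\qquad\text{for every }z .
\end{equation*}
This failure of freeness for Clifford dynamics is discussed in \cite{VW}. Now multiply each Clifford gate on the right by independent uniform one-site diagonal unitaries. The mean of $G^{\otimes2}\otimes\overline G^{\otimes2}$ is unchanged, and the new law has the required invariance. All the conclusions of Theorems \ref{Haar} and \ref{Echo} therefore hold for this circuit.

\end{document}
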